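# The modulus of continuity of Lyapunov exponents of random matrix products

Claude

*Autonomous unpublished manuscript*

**Abstract.** At every compactly supported law on $\mathrm{GL}_d(\mathbb R)$, all Lyapunov exponents have modulus of continuity $C/\log(1/\delta)$ in the Wasserstein–Hausdorff distance. For the top exponent we prove a dichotomy, decided by an algebraic criterion: either it is pointwise Hölder, or its modulus has exact order $1/\log(1/\delta)$. For finitely supported laws we also prove that a simple top exponent is Hölder on a whole neighbourhood, with no irreducibility assumption.

## 1. Introduction

Let $\mathcal P$ be the set of compactly supported probability measures on $\mathrm{GL}_d(\mathbb R)$. For $\nu\in\mathcal P$, let $A_n=g_n\cdots g_1$, where the $g_i$ are independent with law $\nu$. Let $\lambda_1(\nu)\ge\dots\ge\lambda_d(\nu)$ be the Lyapunov exponents, with multiplicity.

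We write $\operatorname{dist}(\nu,\nu')$ for the $1$-Wasserstein distance plus the Hausdorff distance of the supports, both for the metric $\|g-h\|+\|g^{-1}-h^{-1}\|$. The distances $\delta_{\mathfrak T,\theta}$ of [BSTV] are locally bounded above and below by powers of $\operatorname{dist}$, so our results hold for them too.

### Previous results

The exponents are continuous on $\mathcal P$, by Bocker–Viana [BV] for $d=2$ and Avila–Eskin–Viana [AEV] in general. The best quantitative results I know of are the following.

* **Simple top exponent, pointwise estimates.** Tall and Viana [TV] proved pointwise Hölder continuity when $d=2$ and $\lambda_1>\lambda_2$. Barreto, Sánchez, Tall and Viana [BSTV] extended this to all $d$ when the equator, the largest invariant subspace of slower growth, has dimension at most one. Barrientos [Ba] removed the restriction on the equator, using [AEV].
* **Multiple top exponent.** A modulus $(\log 1/\delta)^{-\gamma}$ is known for $d=2$ [TV]. Tall [Ta] obtains $\gamma=1/2$ for two-dimensional Markov cocycles. In higher dimension, Liu and Viana [LV] prove such a modulus at semisimple laws with $\lambda_1=\lambda_d$. Hölder continuity can fail [DKS].
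* **Estimates on a neighbourhood.** A simple $\lambda_1$ is locally Hölder under irreducibility-type assumptions (Le Page [LP]; see [BM] for extensions). Without them, Duarte and Klein [DK] obtained, for $d=2$ and finite support, the weaker modulus $\exp(-c(\log1/\delta)^b)$ with $b<1$.

### New results

Put the matrices of $\operatorname{supp}\nu$ in block upper triangular form with irreducible diagonal blocks, acting on spaces $V_j$. Let $\nu^{ss}$ be the law of the block diagonal part. Let $F$ be the sum of the $V_j$ whose top exponent is $\lambda_1(\nu)$, and $E$ the sum of the others. Let $H$ be the Zariski closure of the group generated by $\operatorname{supp}\nu^{ss}$, and $H^\circ$ its Zariski identity component. Write $F=F_1\oplus\dots\oplus F_k$ with each $F_i$ irreducible under $H^\circ$.

**Definition.** The law $\nu$ is *balanced* if every $h\in H^\circ$ has the same spectral radius on $F_1,\dots,F_k$.

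If $\lambda_1>\lambda_2$, or if $\nu$ is strongly irreducible (proximal or not), then $k=1$ and $\nu$ is balanced. The law of $\operatorname{diag}(a,b)$ with $\mathbb E\log|a|=\mathbb E\log|b|$ is balanced exactly when $|a|=|b|$ almost surely.

**Theorem A.** *For every $\nu\in\mathcal P$ there are $C,c,\beta,\delta_0>0$ such that the following hold for $0<\delta<\delta_0$.*

1. *If $\operatorname{dist}(\nu,\nu')\le\delta$, then*
$$-C\delta^\beta\le\lambda_1(\nu')-\lambda_1(\nu)\le \frac{C}{\log(1/\delta)}.$$
2. *If $\nu$ is balanced and $\operatorname{dist}(\nu,\nu')\le\delta$, then $|\lambda_1(\nu')-\lambda_1(\nu)|\le C\delta^\beta$.*
3. *If $\nu$ is not balanced, there is $\nu'$ with $\operatorname{dist}(\nu,\nu')\le\delta$ and $\lambda_1(\nu')\ge\lambda_1(\nu)+c/\log(1/\delta)$.*

*In particular, $\lambda_1$ is pointwise Hölder at $\nu$ if and only if $\nu$ is balanced.*

The maps $g\mapsto\wedge^jg$ are locally Lipschitz, so part 1 applies to each sum $\lambda_1+\dots+\lambda_j$. Taking differences gives:

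**Corollary.** *For every $\nu\in\mathcal P$ there is $C$ such that $|\lambda_j(\nu')-\lambda_j(\nu)|\le C/\log(1/\delta)$ for all $j$, whenever $\operatorname{dist}(\nu,\nu')\le\delta$ and $\delta$ is small.*

For $a=(a_1,\dots,a_m)\in\mathrm{GL}_d(\mathbb R)^m$ and a probability vector $p$ with positive entries, write $\lambda_j(a,p)=\lambda_j(\sum p_i\delta_{a_i})$.

**Theorem B.** *If $\lambda_1(a,p)>\lambda_2(a,p)$, there are $C,\beta>0$ and a neighbourhood of $(a,p)$ in which any two points satisfy*
$$|\lambda_1(b,q)-\lambda_1(b',q')|\le C\big(\|b-b'\|+\|q-q'\|\big)^\beta .$$

Theorem A contains the main theorems of [BSTV] and [Ba]. Its lower bound can also be deduced from [Ba] using exterior powers. We give a short independent proof that does not use [AEV], so it also reproves their continuity theorem. The general upper bound, the characterization of Hölder points, the Corollary and Theorem B are new. Theorem B is new even for $d=2$. We do not determine the best $\beta$.

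### Results used

An *exponential moment* means $\int\max(\|h\|,\|h^{-1}\|)^t\,d\mu<\infty$ for some $t>0$. Besides the basic structure theory of real reductive groups, we use the following.

**(T1)** [FK] The top exponent of a block triangular law in $\mathcal P$ is the largest top exponent of its diagonal blocks. Suppose all nonzero invariant subspaces have top exponent $\lambda$. Then $\frac1n\log|A_nx|\to\lambda$ almost surely for each $x\ne0$, and $\frac1n\mathbb E\log|A_nx|\to\lambda$ uniformly on the unit sphere.

**(T2)** ([GM], [Gu]; see [BQ, Theorem 14.1].) Let $\mu$ be a law on $\mathrm{GL}(Z)$ with an exponential moment, where $Z$ is Euclidean. Suppose the Zariski closure of the semigroup generated by $\operatorname{supp}\mu$ is strongly irreducible and contains a proximal element. Then, for some $\alpha>0$, the stationary measure $\eta$ on $\mathbb PZ$ satisfies $\sup_{|\phi|=1}\int|\langle\phi,\omega\rangle|^{-\alpha}d\eta(\omega)<\infty$, with $\omega$ a unit representative.

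**(T3)** [BQ, Theorem 13.17 and Proposition 13.19] Let $\mu$ be a Zariski dense law with an exponential moment on a Zariski connected real reductive group. Let $\mathfrak h$ be its Lie algebra, $\mathfrak a$ a Cartan subspace, and $\kappa$ the Cartan projection. For the random product $B_j$, the vector $\kappa(B_j)$, centred by $j$ times the Lyapunov vector and divided by $\sqrt j$, converges in law to a centred Gaussian. The support of this Gaussian contains $\mathfrak a\cap[\mathfrak h,\mathfrak h]$.

**(T4)** [Pr, Theorem 3.4] Every word in $d\times d$ matrices $b_1,\dots,b_m$ is a linear combination of words of length less than $2^d$, with coefficients that are polynomials in the entries of the $b_i$.

## 2. Escape from a slow subspace

This section shows that a perturbed walk spends little time near a slowly growing subspace of any dimension. If the walk can be trapped for time $N$, we find a subspace that is almost preserved by all but a fraction $O(1/N)$ of the matrices. By induction on the dimension, the trap is then entered with probability of order $1/N$, so its expected cost does not depend on $N$.

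Let $M\ge2$ and $0<\gamma\le1$. An *$(M,\gamma,\varepsilon)$-system* consists of nonzero Euclidean spaces $V,F$, a linear map $\pi:V\to F$ with $\|\pi\|\le1$, and a random pair $(g,D)\in\mathrm{GL}(V)\times\mathrm{GL}(F)$. With $r(x)=|\pi x|/|x|$, we require:

* **(S1)** $\|g^{\pm1}\|,\|D^{\pm1}\|\le M$.
* **(S2)** $\|\pi g-D\pi\|\le\varepsilon$.
* **(S3)** $|gx|\le e^{-\gamma}|x|$ whenever $r(x)<1/M$.
* **(S4)** $\mathbb E\log|Dy|\ge\gamma$ for every unit $y\in F$.

Suppose $\dim V\le d$. Let $A_n$ be the product of $n$ independent copies of $g$, and put
$$x_n=A_nx,\quad U=\{r\ge1/M\},\quad \tau=\inf\{n\ge0:x_n\in U\},\quad L=\log(1/\varepsilon),\quad\theta=\varepsilon^{10^{-d}}.$$
In this section, constants depend only on $(d,M,\gamma)$, and $\varepsilon$ is small in terms of these.

**Proposition 2.1.** *There are $C_*,b>0$ such that:*

* *(a) $\mathbb E_x\tau\le C_*L$ if $r(x)\ge\theta$;*
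* *(b) $\mathbb E\log|x_\sigma|\ge\log|\pi x|+\frac\gamma4\mathbb E\sigma$ if $r(x)\ge\sqrt\theta$ and $\sigma$ is a bounded stopping time;*
* *(c) $\sum_{j<n}\mathbb P(r(x_j)<\theta)\le\varepsilon^bn$ for all $n$ if $r(x)\ge\sqrt\theta$.*

### 2.1. Return times control growth

Suppose $r(x)\ge\sqrt\varepsilon$. Then $|\pi gx-D\pi x|\le M\sqrt\varepsilon\,|D\pi x|$. Hence $Z=\log(|\pi gx|/|\pi x|)$ satisfies
$$|Z|\le\log 2M,\qquad \mathbb EZ\ge\gamma/2,\qquad\text{and}\qquad r(gx)\ge r(x)/(2M^2).\tag{1}$$
By Taylor expansion, $\mathbb Ee^{-\beta Z}\le e^{-\beta\gamma/4}$ for a constant $\beta>0$. If also $x\notin U$, then (S3) gives $\mathbb E\,r(gx)^{-\beta}\le e^{-\beta\gamma/4}r(x)^{-\beta}$.

For $\sqrt\varepsilon\le t\le 1/M$, let $\tau_t=\inf\{n:r(x_n)<t\}$. The process $e^{\beta\gamma n/4}r(x_n)^{-\beta}$, stopped at $\tau\wedge\tau_t$, is a supermartingale. So for $r(x)\ge t$,
$$\mathbb P_x(\tau_t<\tau)\le(t/r(x))^\beta,\qquad \mathbb P_x(\tau\wedge\tau_t>n)\le e^{-\beta\gamma n/4}r(x)^{-\beta}.\tag{2}$$

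**Lemma 2.2.** *Let $T\ge1$, and suppose that*
$$\mathbb E_x(\tau\wedge T)\le L^2\quad\text{whenever } r(x)\ge\theta.\tag{3}$$
*Then (b) holds for $\sigma\le T$, and (c) holds for $n\le T$, with $b=10^{-d}\beta/4$.*

*Proof.* Put $t=2M^2\theta$. A *lapse* is a time interval $[n_1,n_2)$ that starts when $r$ falls below $t$ and ends at the next visit to $U$. The next lapse starts at the first later time with $r<t$. By (1), $r\ge\theta$ at the start of each lapse. By (3), the part of a lapse that precedes $\sigma$ has conditional expected length at most $L^2$.

To each lapse attach the time $s$ just after the last preceding visit to $U$, or $s=0$ if there is none. Distinct lapses give distinct $s$. We have $r(x_s)\ge\sqrt\theta$, and from time $s$ the walk reaches $\{r<t\}$ before $U$. The event $\{s<\sigma\}$ is determined at time $s$. So (2) bounds the expected number of lapses starting before $\sigma$ by $(t/\sqrt\theta)^\beta\,\mathbb E\sigma$.

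Thus the total time $\Lambda$ spent in lapses before $\sigma$ satisfies
$$\mathbb E\Lambda\le(2M^2\sqrt\theta)^\beta L^2\,\mathbb E\sigma\le\varepsilon^b\,\mathbb E\sigma .$$
Taking $\sigma=n$ proves (c).

At a time outside the lapses, the next increment of $\log|\pi x_n|$ has conditional mean at least $\gamma/2$, by (1). Over a complete lapse of length $\ell$, the value of $r$ increases, so $\log|\pi x_n|$ decreases by at most $\ell\log M$. If a lapse starting at $n_1$ is interrupted by $\sigma$, then $\log|x_\sigma|\ge\log|\pi x_{n_1}|-(\sigma-n_1)\log M$. Summing,
$$\mathbb E\log|x_\sigma|\ge\log|\pi x|+\tfrac\gamma2\,\mathbb E(\sigma-\Lambda)-(\log M)\,\mathbb E\Lambda .$$
This gives (b) for small $\varepsilon$. ∎

### 2.2. A long trap gives an almost invariant subspace

For subspaces of equal dimension, let $\angle(W,W')$ be the norm of the difference of their orthogonal projections. It equals the largest distance from a unit vector of $W'$ to $W$. It satisfies $\angle(hW,hW')\le\|h\|\|h^{-1}\|\angle(W,W')$.

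**Lemma 2.3.** *There are constants $c,N_0>0$ with the following property. Let $N\ge N_0$ and $\eta>0$, and suppose some unit vector $x$ has $\mathbb P(|A_Nx|>e^{-\gamma N})\le\eta$. Then there is a subspace $W\ne0$ with*
$$\mathbb P\big(\|A_N|_W\|>e^{-\gamma N/2}\big)\le11^d\eta,\qquad \mathbb P\big(\angle(gW,W)>e^{-cN}\big)\le\frac1{cN}.\tag{4}$$

*Proof.* Put $s=\gamma N/(2d)$ and $t_i=e^{-\gamma N+is}$ for $0\le i\le d$. Call $W$ *$i$-slow* if $\mathbb P(\|A_N|_W\|>t_i)\le11^i\eta$. The maximal dimensions $k_i$ of $i$-slow subspaces satisfy $1\le k_0\le\dots\le k_d\le d$. Choose $i<d$ with $k_i=k_{i+1}$, and an $i$-slow $W$ of dimension $k_i$. The first inequality in (4) holds.

Put $J=\lfloor s/(10\log M)\rfloor$ and $\rho=3M^{2J}e^{-s}$. We claim that
$$\mathbb P\big(\angle(A_jW,W)>\rho\big)\le1/10\qquad(0\le j\le J).\tag{5}$$
The product $B=g_{N+j}\cdots g_{j+1}$ is independent of $A_j$, has the law of $A_N$, and satisfies $\|B|_{A_jW}\|\le M^{2j}\|A_N|_W\|$. By Markov's inequality, with probability at least $9/10$, the subspace $A_jW$ takes a value $W'$ for which
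$$\mathbb P\big(\|A_N|_{W'}\|>M^{2J}t_i\big)\le10\cdot11^i\eta .$$
Fix such a $W'$, and suppose a unit vector $w'\in W'$ is at distance more than $\rho$ from $W$. Outside an event of probability at most $11^{i+1}\eta$,
$$\|A_N|_{W+\mathbb Rw'}\|\le t_i+2M^{2J}t_i/\rho\le t_{i+1}.$$
This contradicts $k_{i+1}=k_i$, and proves (5).

Call $g$ *exceptional* if $\angle(gW,W)>4M^{2J}\rho$, and let $q$ be the probability of this. For $1\le j\le J$, let $A^{(j)}$ be the product $A_J$ with the factor $g_j$ deleted.

Suppose $A_JW$, $A^{(j)}W$ and $A_{j-1}W$ are all within $\rho$ of $W$. Cancelling $g_J\cdots g_{j+1}$ gives $\angle(g_jA_{j-1}W,A_{j-1}W)\le2M^{2J}\rho$. Hence $\angle(g_jW,W)\le(M^2+2M^{2J}+1)\rho$, so $g_j$ is not exceptional.

Let $G=\{\angle(A_JW,W)\le\rho\}$. Both $A^{(j)}$ and $A_{j-1}$ are independent of $g_j$, so (5) gives $\mathbb P(G\cap\{g_j\text{ exceptional}\})\le q/5$. Let $X$ count the exceptional matrices among $g_1,\dots,g_J$, and put $\mu=\mathbb EX=qJ$. Since $\mathbb EX^2\le\mu+\mu^2$, Cauchy–Schwarz and (5) give
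$$\mu=\mathbb E[X;G]+\mathbb E[X;G^c]\le\mu/5+\sqrt{(\mu+\mu^2)/10}.$$
This forces $\mu\le1$, that is, $q\le1/J$. Finally, $4M^{2J}\rho\le12e^{-3s/5}\le e^{-s/2}$ for large $N$. The second inequality in (4) follows. ∎

### 2.3. Proof of Proposition 2.1

We use induction on $d$, for all $M$ and $\gamma$ at once. For $d=1$ the argument will not need the inductive hypothesis.

It suffices to find $C_*$, independent of $T$, such that (3) implies $\mathbb E_x(\tau\wedge T)\le C_*L$ whenever $r(x)\ge\theta$. Indeed, (3) holds for $T=1$. Since $C_*L+1\le L^2$, it then passes from $T$ to $T+1$. This gives (a), and Lemma 2.2 gives (b) and (c).

So assume (3), and fix a unit vector $x$ with $r(x)\ge\theta$.

**Step 1: the lifetime of the trap.** Put $p_0=\gamma/(8\log M)$ and $\eta=11^{-d}p_0/4$. By the Markov property, $m(n)=\sup_{y\ne0}\mathbb P_y(\tau\ge n)$ is submultiplicative. Let $N$ be the largest $n\le T$ with $m(n)>1-\eta$. Either $N=T$ or $m(N+1)\le1-\eta$. In both cases,
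$$\mathbb E_y(\tau\wedge T)\le(N+1)/\eta\qquad\text{for all }y\ne0.\tag{6}$$

Put $K=20\gamma^{-2}\log M$. If $N\le KL$, we are done. Assume $N>KL$. On $\{\tau\ge N\}$, (S3) gives $|A_Ny|\le e^{-\gamma N}|y|$. So Lemma 2.3 provides $W$ satisfying (4).

**Step 2: $\|\pi|_W\|\le\varepsilon^{1/3}$.** Suppose a unit vector $w\in W$ has $r(w)>\varepsilon^{1/3}$. By (2) with $t=\sqrt\varepsilon$, we have $\mathbb P_w(\tau\le4L/\gamma)\ge1/2$.

For a unit vector $y\in U$, Lemma 2.2 gives $\mathbb E\log|A_Ny|\ge\gamma N/4-\log M\ge\gamma N/8$. Since $\log|A_Ny|\le N\log M$, it follows that $\mathbb P(|A_Ny|\ge1)\ge p_0$.

By the strong Markov property, with probability at least $p_0/2$ we have both $\tau\le 4L/\gamma$ and $|A_{\tau+N}w|\ge|A_\tau w|$. On that event,
$$|A_Nw|\ge M^{-2\tau}\ge M^{-8L/\gamma}>e^{-\gamma N/2}.$$
This contradicts (4), because $11^d\eta=p_0/4$.

Since $r(x)\ge\theta>\varepsilon^{1/3}$, we conclude that $0\ne W\ne V$. In particular, the case $N>KL$ does not occur when $d=1$.

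**Step 3: the quotient system.** Let $P$ be the orthogonal projection onto $W^\perp$. Call $g$ *good* if $\angle(gW,W)\le e^{-cN}$. The probability $q$ of not being good is at most $1/(cN)$.

Condition $(g,D)$ on $g$ being good, and put $\bar g=Pg|_{W^\perp}$. Together with $\pi|_{W^\perp}$, this is a $(2M,\gamma/2,\varepsilon^{1/4})$-system:

* For unit $y\in W^\perp$, the distance from $gy$ to $gW$ is at least $1/M$. Hence $|\bar gy|\ge1/M-Me^{-cN}\ge1/(2M)$, which gives (S1).
* By Step 2, the error in (S2) is at most $\varepsilon+M\varepsilon^{1/3}\le\varepsilon^{1/4}$.
* (S3) follows from $|\bar gy|\le|gy|$.
* The conditional mean in (S4) is at least $\gamma-q\log M\ge\gamma/2$.

This system has dimension at most $d-1$, and its parameter $\theta$ is our $\theta^{5/2}$. The vector $y_0=Px$ has $|y_0|\le1$ and $|\pi y_0|\ge\theta/2\ge\theta^{5/4}$. So the inductive statement (b) applies to $y_0$.

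Realize the quotient walk $y_n$ by using $g_n$ when it is good, and an independent good sample otherwise. Let $\sigma=\inf\{n:|y_n|\ge2\}$. Applying (b) to $\sigma\wedge n$ and letting $n\to\infty$ gives
$$\mathbb E\sigma\le(8/\gamma)\log(4M/\theta)\le C_1L.$$

**Step 4: comparison.** For good $g$ we have $\|Pg(I-P)\|\le Me^{-cN}$. If $g_1,\dots,g_n$ are all good, induction on $n$ therefore gives
$$|Px_n-y_n|\le nM^ne^{-cN}.$$
This is at most $1$ when $n\le N_1:=\lfloor cN/\log2M\rfloor$.

If $\sigma\le N_1$ and $g_1,\dots,g_\sigma$ are good, then $|x_\sigma|\ge1$. As $\sigma\ge1$, (S3) then forces $\tau<\sigma$. The event $\{\sigma\ge n\}$ is independent of $g_n$, so
$$\mathbb P(\tau>\sigma)\le(q+1/N_1)\,\mathbb E\sigma\le C_2L/N .$$
The Markov property at $\sigma$ and (6) now give
$$\mathbb E_x(\tau\wedge T)\le C_1L+\frac{C_2L}{N}\cdot\frac{N+1}\eta\le C_*L .\qquad∎$$

## 3. Martingales for the unperturbed product

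In this section $\nu=\nu^{ss}$ and $\lambda=\lambda_1(\nu)$. From now on, constants may depend on $\nu$.

The group $H$ acts completely reducibly, so it is reductive. The walk $A_n$ projects to an irreducible walk on the finite group $Q=H/H^\circ$. Let $T_1<T_2<\cdots$ be its return times to the identity, let $B_j=A_{T_j}$, and let $\mu$ be the law of $B_1$.

Since $T_1$ has an exponential tail, $\mu$ has an exponential moment. The semigroup generated by $\operatorname{supp}\mu$ contains every product of elements of $\operatorname{supp}\nu$ that lies in $H^\circ$. It is therefore Zariski dense in $H^\circ$.

Split each $V_j$ into $H^\circ$-irreducible summands. Choose an inner product for which all these summands are orthogonal and $H^\circ$ is stable under transposition (Mostow's theorem). We have the Iwasawa and Cartan decompositions
$$H^\circ=K\exp(\mathfrak a)\,\mathsf N=K\exp(\mathfrak a^+)K,$$
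with $K$ orthogonal and $\mathfrak a$ consisting of symmetric matrices. Each irreducible summand $Y$ has a highest restricted weight $\chi\in\mathfrak a^*$, and $\|h|_Y\|=e^{\chi(\kappa(h))}$.

Equal highest weights give equal norms, hence equal spectral radii. The converse follows by testing on $\exp\mathfrak a^+$. Thus **$\nu$ is balanced if and only if all summands of $F$ have the same highest weight.**

Call a sum $Y$ of summands *pure* if they share one highest weight. By (T1) and the norm formula, every nonzero vector of a pure $Y$ grows almost surely at the same rate $\lambda_Y$. For $s\in Q$, the subspace $sY$ is well defined.

The next lemma adapts the solution of the cohomological equation by Benoist and Quint [BQ2].

**Lemma 3.1.** *Let $Y$ be pure. There are functions $u(s,\cdot)$ on $sY\setminus\{0\}$, for $s\in Q$, that are Hölder on the unit sphere and satisfy $u(s,ty)=u(s,y)+\log t$ for $t>0$, such that*
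$$\mathbb E\,u(gs,gy)=u(s,y)+\lambda_Y .$$
*Moreover, for all unit $y\in Y$ and all $j$,*
$$\mathbb E\big[\log\|B_j|_Y\|-\log|B_jy|\big]\le C.\tag{7}$$

*Proof.* Let $Y^\chi\subset Y$ be the highest weight space, and $l$ its dimension. The group $\exp(\mathfrak a)\mathsf N$ acts on it by scalars. So $\mathcal X=\{hY^\chi:h\in H^\circ\}$ is a compact $K$-orbit, and each $h\in H^\circ$ maps each $\xi\in\mathcal X$ onto $h\xi$ by a similarity. With $\Pi_\xi$ the orthogonal projection onto $\xi$, this gives
$$|\Pi_\xi hy|=\|\Pi_\xi h\|\;|\Pi_{h^{T}\xi}\,y|.\tag{8}$$

Let $\eta$ be a probability measure on $\mathcal X$ that is stationary for the transpose of $\mu$. We claim that for some $\alpha\in(0,1]$,
$$\sup_{y\in Y,\ |y|=1}\int|\Pi_\xi y|^{-\alpha}\,d\eta(\xi)<\infty.\tag{9}$$

Let $\omega_\xi\in\wedge^lY$ be a unit $l$-vector representing $\xi$, and let $Z$ be the span of all $\omega_\xi$. For $a$ in the interior of $\mathfrak a^+$, the top eigenvalue of $\exp a$ on $\wedge^lY$ is simple, with eigenline $\wedge^lY^\chi$. This line therefore lies in one irreducible summand of $\wedge^lY$, which must be $Z$. So $Z$ is irreducible and proximal. It is strongly irreducible because $H^\circ$ is Zariski connected.

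We have $|\Pi_\xi y|=|\iota_y\omega_\xi|$, where $\iota_y$ is contraction with $y$. The spaces $\xi\in\mathcal X$ span $Y$, so $\iota_y|_Z\ne0$. By compactness, $\|\iota_y|_Z\|\ge c$ for unit $y$. Hence $|\Pi_\xi y|\ge c|\langle\phi_y,\omega_\xi\rangle|$ for some unit $\phi_y\in Z$, and (T2) gives (9).

Define $v(y)=\int\log|\Pi_\xi y|\,d\eta(\xi)$. It is bounded and Hölder on the unit sphere, by (9) and the inequality
$$|\log a-\log b|\le\alpha^{-1}|a-b|^\alpha(a^{-\alpha}+b^{-\alpha}).$$
By (8) and stationarity,
$$\mathbb E\,v(B_jy)-v(y)=\mathbb E\int\log\|\Pi_\xi B_j\|\,d\eta(\xi).$$
The right side does not depend on $y$, so by iteration it equals $j\ell$ for a constant $\ell$. Since $v-\log|\cdot|$ is bounded, $\ell=\lambda_Y\mathbb ET_1$.

For each $h\in H^\circ$ there is a unit $z\in Y$ with $\|\Pi_\xi h\|\ge\|h|_Y\|\,|\Pi_\xi z|$ for all $\xi$. Thus $\mathbb E\log\|B_j|_Y\|\le j\ell+C$. Since also $\mathbb E\log|B_jy|\ge j\ell-C$, we obtain (7).

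Finally, let $T^s=\min\{n\ge0:A_ns=1\text{ in }Q\}$, and set
$$u(s,y)=\mathbb E\big[v(A_{T^s}y)-\lambda_YT^s\big].$$
For $s\ne1$, the required identity follows by conditioning on the first step. For $s=1$, it is the equality $\mathbb Ev(B_1y)=v(y)+\lambda_Y\mathbb ET_1$.

For $\alpha'\le\alpha$, the $\alpha'$-Hölder constant of $y\mapsto v(hy)$ on the sphere is $O((\|h\|\|h^{-1}\|)^{\alpha'})$. As $T^s$ has an exponential tail, $u(s,\cdot)$ is $\alpha'$-Hölder for small $\alpha'$. ∎

Let $\mathbb R^d=\bigoplus_iY_i$ be a decomposition into pure subspaces. Each $Y_i$ lies either in $F$, with rate $\lambda$, or in $E$, with a smaller rate. Let $x^{s,i}$ be the components of $x$ in $\bigoplus_i sY_i$. Let $u_i(s,x)$ be the function of Lemma 3.1 for $Y_i$, evaluated at $x^{s,i}$, with value $-\infty$ if $x^{s,i}=0$.

Then $u_i=\log|x^{s,i}|+O(1)$. For some $\alpha\in(0,1]$, each $e^{u_i}$ is $\alpha$-Hölder on the unit sphere of $\mathbb R^d$. When $x^{s,i}\neq0$, the increments $\Delta_i=u_i(gs,gx)-u_i(s,x)$ satisfy
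$$|\Delta_i|\le C,\qquad\mathbb E\Delta_i=\lambda_{Y_i}\le\lambda.\tag{10}$$

## 4. Proof of Theorem A

### 4.1. Reduction and a comparison principle

Say that $\nu'$ is *$\delta$-close* to $\nu$ if there is a coupling $(g,g')$ with $\mathbb E\|g-g'\|\le\delta$, and every point of $\operatorname{supp}\nu'$ is within $\delta$ of $\operatorname{supp}\nu$ in norm. This holds when $\operatorname{dist}(\nu,\nu')\le\delta$.

Conjugate by the matrix acting as $t^{-j}$ on $V_j$, where $t=\delta^{1/d}$. This multiplies the blocks above the diagonal by at most $t$, and every block by at most $t^{1-d}$. The conjugate of $\nu'$ is therefore $C\delta^{1/d}$-close to $\nu^{ss}$. Conjugation preserves exponents, and $\lambda_1(\nu^{ss})=\lambda_1(\nu)$ by (T1). So for parts 1 and 2 we may assume that $\nu=\nu^{ss}$ and that $\nu'$ is $\delta$-close to $\nu$.

Let $\Phi:Q\times(\mathbb R^d\setminus\{0\})\to\mathbb R$ satisfy $\Phi(s,tx)=\Phi(s,x)+\log t$. Suppose it is $\alpha$-Hölder on the unit sphere with constant $\Lambda\ge1$. Put
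$$\psi(s,x)=\mathbb E\,\Phi(gs,gx)-\Phi(s,x).$$
Take independent copies $(g_n,g_n')$ of the coupling. Let $s_n\in Q$ be the class of $g_n\cdots g_1$, and let $x_n=g'_n\cdots g'_1x$.

We have $|\Phi(gs,g'x)-\Phi(gs,gx)|\le C\Lambda\|g-g'\|^\alpha$, and $\Phi-\log|\cdot|$ is bounded. Telescoping gives
$$\limsup_{n\to\infty}\frac1n\Big|\mathbb E\log|x_n|-\sum_{j<n}\mathbb E\psi(s_j,x_j)\Big|\le C\Lambda\delta^\alpha.\tag{11}$$
For every $x\neq0$ we have $\limsup\frac1n\mathbb E\log|x_n|\le\lambda_1(\nu')$. Equality holds for almost every $x$, by the theorems of Oseledets and Fubini. In particular,
$$\lambda_1(\nu')\le\sup\psi+C\Lambda\delta^\alpha.\tag{12}$$
Since $\psi$ is continuous, it suffices to bound it where all $x^{s,i}\ne0$.

### 4.2. The general upper bound

Take the $Y_i$ irreducible. Let $\zeta_i$ be independent variables with a fixed smooth density supported in $[0,1]$. For $R\ge1$, define the smoothed maximum
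$$S(a)=\mathbb E\max_i(a_i+R\zeta_i).$$
Its gradient is a probability vector. Its second derivatives are $O(1/R)$, because it is the convolution of a Lipschitz function with a smooth kernel at scale $R$.

Put $\Phi=S((u_i)_i)$. Taylor's formula and (10) give $\psi\le\lambda+C/R$.

On the unit sphere, $\max_iu_i\ge-C$. So $\Phi$ is unchanged there if each $u_i$ is replaced by $\max(u_i,-C-R)$. Since $e^{u_i}$ is Hölder, we get $\Lambda\le Ce^R$. Now (12) gives
$$\lambda_1(\nu')\le\lambda+C/R+Ce^R\delta^\alpha .$$
Choosing $R=\frac\alpha2\log(1/\delta)$ proves the upper bound in part 1.

### 4.3. The upper bound for balanced laws

Now $F$ is pure, so we take $Y_1=F$. For $i\ge2$, the variable $\Delta_i-\Delta_1$ is bounded and has mean $\lambda_{Y_i}-\lambda<0$. Hence there is a fixed $t\in(0,1]$ with $\mathbb Ee^{t(\Delta_i-\Delta_1)}\le1$ for all $i$.

Put $\Phi=t^{-1}\log\sum_ie^{tu_i}$; a similar regularization is used in [Ba]. This function is $t\alpha$-Hölder on the sphere. With $w_i=e^{tu_i}/\sum_je^{tu_j}$, Jensen's inequality gives
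$$\psi=\mathbb E\Delta_1+t^{-1}\,\mathbb E\log\sum_iw_ie^{t(\Delta_i-\Delta_1)}\le\lambda .$$
By (12), with exponent $t\alpha$, we get $\lambda_1(\nu')\le\lambda+C\delta^{t\alpha}$.

### 4.4. The lower bound

Let $\pi$ be the orthogonal projection onto $F$, and $r(x)=|\pi x|/|x|$. Put $u_F=\max\{u_i:Y_i\subset F\}$. For $\pi x\ne0$,
$$\big|u_F(s,x)-\log|\pi x|\big|\le C_0,\qquad\mathbb E\,u_F(gs,gx)\ge u_F(s,x)+\lambda.\tag{13}$$
Start the perturbed walk at a unit vector $x\in F$, and put $\varepsilon=\delta^{\alpha/2}$. We claim that, for some $b>0$,
$$\limsup_{n\to\infty}\frac1n\sum_{j<n}\mathbb P(r(x_j)<\varepsilon)\le\varepsilon^b.\tag{14}$$

This is trivial if $E=0$. Otherwise, iterating (13) gives $\mathbb E\log|A_ny|\ge n\lambda-2C_0$ for unit $y\in F$. The top exponent on $E$ is less than $\lambda$. So we can fix $n_0$ such that
$$\mathbb E\log|A_{n_0}y|\ge\mathbb E\log\|A_{n_0}|_E\|+4\qquad(y\in F,\ |y|=1).$$
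Put
$$A'=g'_{n_0}\cdots g'_1,\qquad \rho=e^2\|A'|_E\|,\qquad \hat g=A'/\rho,\qquad D=\pi A'|_F/\rho .$$
For a large fixed $M$ and small $\delta$, the pair $(\hat g,D)$ is an $(M,1,\varepsilon)$-system:

* Every value of $A'$ is within $C\delta$ of a product of $n_0$ elements of $\operatorname{supp}\nu$, and such products commute with $\pi$. This gives (S1), and (S2) with error $C\delta\le\varepsilon$.
* The bound $|\hat gx|\le e^{-2}|x|+\|\hat g\||\pi x|$ gives (S3) for large $M$.
* The coupling gives $\mathbb E\log|Dy|\ge4-2-C\delta\ge1$, which is (S4).

By Proposition 2.1(c), the multiples of $n_0$ at which $r<\theta$ have expected frequency at most $\varepsilon^b$. Also $r(g'x)\ge c\,r(x)-C\delta$. So if $r\ge\theta$ at some time, then $r\ge\varepsilon$ during the next $n_0$ steps. This proves (14).

Now take $\Phi=\max(u_F,\ \log|x|+\log\varepsilon-C_0)$, for which $\Lambda\le C/\varepsilon$. Where $r\ge\varepsilon$ we have $\Phi=u_F$, so $\psi\ge\lambda$ by (13). Everywhere, $\psi\ge-C$ by (10). Hence (11) and (14) give
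$$\lambda_1(\nu')\ge\lambda-C\varepsilon^b-C\delta^\alpha/\varepsilon=\lambda-C\delta^{\alpha b/2}-C\delta^{\alpha/2}.$$
This completes parts 1 and 2.

### 4.5. Unbalanced laws

We first show that an unbalanced law satisfies
$$\mathbb E\log\|A_n\|\ge n\lambda+c\sqrt n-C\qquad(n\ge1).\tag{15}$$
The norm of a block triangular matrix dominates that of its diagonal part, up to a constant factor. So it suffices to prove (15) for $\nu^{ss}$.

Choose irreducible summands $Y_1,Y_2\subset F$ with highest weights $\chi_1\neq\chi_2$. Put $\varphi=\chi_1-\chi_2$ and
$$X_j=\log\|B_j|_{Y_1}\|-\log\|B_j|_{Y_2}\|=\varphi(\kappa(B_j)).$$
Both summands have rate $\lambda$, so $X_j/j\to0$. By (T3), $X_j/\sqrt j$ converges in law to a centred Gaussian. Its variance is positive if $\varphi$ does not vanish on $\mathfrak a\cap[\mathfrak h,\mathfrak h]$.

Suppose instead that $\varphi$ vanishes there. Consider the homomorphism
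$$f(h)=\frac{\log|\det(h|_{Y_1})|}{\dim Y_1}-\frac{\log|\det(h|_{Y_2})|}{\dim Y_2}.$$
It vanishes on $K$ and on $\exp(\mathfrak a\cap[\mathfrak h,\mathfrak h])$. A central element $a\in\mathfrak a$ acts on $Y_i$ as the scalar $\chi_i(a)$. Hence $f=\varphi\circ\kappa$, and $X_j$ is a centred sum of i.i.d. variables. The kernel of $f$ is a proper algebraic subgroup of $H^\circ$, so it does not contain $\operatorname{supp}\mu$. The variance is again positive.

Fix unit vectors $y_i\in Y_i$. By (10), $M^i_n=u_i(s_n,A_ny_i)-n\lambda$ are martingales. By (7), $M^1_{T_j}-M^2_{T_j}-X_j$ is bounded in $L^1$. Take $j=\lfloor n/(2\mathbb ET_1)\rfloor$, so that $\mathbb P(T_j\le n)\to1$. Since $|M^1-M^2|$ is a submartingale, for large $n$ we get
$$\mathbb E|M^1_n-M^2_n|\ge\mathbb E\big[|M^1_{T_j}-M^2_{T_j}|;\,T_j\le n\big]\ge c\sqrt n .$$
Now (15) follows from
$$\log\|A_n\|-n\lambda+C\ge\max(M_n^1,M_n^2)=\tfrac12(M^1_n+M^2_n)+\tfrac12|M^1_n-M^2_n|.$$

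Return to the original $\nu$. Let $Z$ be uniform in the operator-norm unit ball of $d\times d$ matrices, independent of $g$. For $0<p<1/2$, put
$$\nu'=(1-p)\,\nu+p\,\operatorname{Law}\big((I+tZ)g\big).$$
With $t$ a small constant multiple of $\delta$, we have $\operatorname{dist}(\nu,\nu')\le\delta$.

For any invertible $B$ there is a unit vector $v$ with $|Bz|\ge\|B\||\langle v,z\rangle|$ for all $z$. For unit $y$, the variable $\langle v,Zy\rangle$ has a bounded density that does not depend on $v$ or $y$. Therefore
$$\mathbb E\log|B(I+tZ)y|\ge\log\|B\|-\log(1/t)-C.$$

A $\nu'$-product alternates independent factors $I+tZ$ with independent copies of $A_T$. Here $T$ is geometric with mean $1/p$ and independent of the matrices. Applying the last inequality to each block, and then (15), gives
$$\lambda_1(\nu')\ge p\big(\mathbb E\log\|A_T\|-\log(1/t)-C\big)\ge\lambda+c_1\sqrt p-2p\log(1/\delta)$$
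for small $\delta$. Choose $\sqrt p=c_1/(4\log(1/\delta))$. Then $\lambda_1(\nu')\ge\lambda+c_1^2/(8\log(1/\delta))$, which proves part 3. ∎

## 5. Proof of Theorem B

In this section $B_n$ is the random product with parameters $(b,q)$, and $\lambda=\lambda_1(a,p)$. As in [DK], continuity will follow from a large deviation estimate that is uniform in the parameters. The following one is exponential, and needs neither simplicity nor irreducibility.

**Proposition 5.1.** *For every $(a,p)$ and $\eta>0$ there are $C,c>0$ such that, for all $(b,q)$ in a neighbourhood of $(a,p)$ and all $n$,*
$$\mathbb P\big(|\log\|B_n\|-n\lambda|>\eta n\big)\le Ce^{-cn}.$$

*Proof.* For the upper tail, choose $n_0$ with $\mathbb E\log\|A_{n_0}\|<n_0(\lambda+\eta/2)$. This inequality persists near $(a,p)$. Submultiplicativity and Hoeffding's inequality give the bound.

For the lower tail we change the norm, depending on $b$, so that slow invariant subspaces disappear in every limit. The idea is analogous to the choice of lattice in Ribet's lemma [Ri].

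**The norm.** Call a composition factor of $\mathbb R^d$ under $a$ *dominant* if its top exponent is $\lambda$. Isomorphic factors have equal exponents. By Wedderburn's theorem, there is a real noncommutative polynomial $f$ such that $f(a)$ acts as the identity on the dominant factors and as zero on the others.

For $b$ near $a$, let $e=e(b)\ne0$ be the spectral projection of $f(b)$ for the disc $|z-1|<1/2$. It depends continuously on $b$. Write $b_w$ for the product along a word $w$, including the empty word. Define the seminorm
$$|x|_b^2=\sum_{|w|<2^d}|e\,b_wx|^2 .$$
Then $|ex|\le|x|_b\le C|x|$. By (T4), $|b_ix|_b\le C|x|_b$, uniformly for $b$ near $a$.

So the kernel $N_b$ of this seminorm is $b$-invariant, and the induced maps $\bar b_i$ on the nonzero Euclidean space $V_b=\mathbb R^d/N_b$ are uniformly bounded. Their eigenvalues are among those of $b_i$, so their determinants are bounded away from zero. Their inverses are therefore uniformly bounded too.

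The induced map $\bar e$ is the corresponding spectral projection of $f(\bar b)$. Since $e^2=e$, we have $|ey|_b\ge|ey|$, and hence
$$\sum_{|w|<2^d}|\bar e\,\bar b_wx|_b^2\ge|x|_b^2\qquad(x\in V_b).\tag{16}$$

**Claim.** There is $n_1$ such that, for each $(b,q)$ near $(a,p)$, some $1\le n\le n_1$ satisfies
$$\mathbb E\log|\bar B_nx|_b\ge n(\lambda-\eta/2)\quad\text{for all unit }x\in V_b.\tag{17}$$

Suppose not. Then there are $(b^j,q^j)\to(a,p)$ for which (17) fails for every $n\le j$. After passing to a subsequence, $N_{b^j}$ converges to an $a$-invariant subspace $N$. Identify the spaces $V_{b^j}$ isometrically with a fixed Euclidean space. Along a further subsequence, $\bar b^j$ converges to a tuple $\tilde a$ of invertible matrices.

For every word $w$, the trace of $\tilde a_w$ is the limit of the traces of $b^j_w$ on $\mathbb R^d/N_{b^j}$. This limit is the trace of $a_w$ on $\mathbb R^d/N$. In characteristic zero, traces determine composition factors. So every composition factor of $\tilde a$ is a composition factor of $a$.

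Inequality (16) passes to the limit, with $\bar e$ replaced by the spectral projection of $f(\tilde a)$ for the eigenvalue $1$. So this projection does not vanish on any nonzero $\tilde a$-invariant subspace. Thus $f(\tilde a)$ has eigenvalue $1$ on each such subspace, which must therefore have a dominant factor.

By (T1), all nonzero $\tilde a$-invariant subspaces have top exponent $\lambda$ for the weights $p$. By (T1) again, $(\tilde a,p)$ satisfies (17) strictly for some $n$. By continuity and compactness of the sphere, so does $(\bar b^j,q^j)$ for large $j$. This contradiction proves the Claim.

**Conclusion.** Take $x$ in the range of $e$ with $|x|=1$, so that $|x|_b\ge1$. Over blocks of the length $n$ given by the Claim, the increments of $\log|B_lx|_b$ are uniformly bounded and have conditional mean at least $n(\lambda-\eta/2)$. Azuma's inequality gives
$$\mathbb P\big(\log|B_lx|_b<l(\lambda-3\eta/4)\big)\le Ce^{-cl}\qquad(l\ge1),$$
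with uniform constants. Since $|B_lx|_b\le C\|B_l\|$, the lower tail follows. ∎

**Proof of Theorem B.** Put $\eta=(\lambda_1(a,p)-\lambda_2(a,p))/4$, and apply Proposition 5.1 to $a$ and to $\wedge^2a$. The ratio of the second singular value of $B$ to the first is $\varrho(B)=\|\wedge^2B\|/\|B\|^2$. Thus $\varrho(B_n)\le e^{-\eta n}$ outside an exponentially small event. Hence, uniformly near $(a,p)$,
$$\mathbb E\,\varrho(B_n)\le Ce^{-cn}.$$

For $g,h$ in a compact subset of $\mathrm{GL}_d(\mathbb R)$ and any $B\ne0$,
$$\big|\log\|hBg\|-\log\|hB\|-\log\|Bg\|+\log\|B\|\big|\le C\varrho(B).$$
Indeed, the expression vanishes when $B$ has rank one. Replacing $B$ by its best rank-one approximation changes each term by $O(\varrho(B))$.

So $\ell_n(b,q)=\mathbb E\log\|B_n\|$ satisfies $|\ell_{n+2}-2\ell_{n+1}+\ell_n|\le Ce^{-cn}$. The differences $\ell_{n+1}-\ell_n$ therefore converge exponentially fast. Their limit is $\lim\ell_n/n=\lambda_1(b,q)$, so
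$$|\ell_{n+1}(b,q)-\ell_n(b,q)-\lambda_1(b,q)|\le Ce^{-cn}.$$

On a small neighbourhood, $\ell_n=\sum_{|w|=n}q_w\log\|b_w\|$ is Lipschitz with constant at most $C_1^n$, for some $C_1>1$. For two parameters at distance $\delta$, it follows that
$$|\lambda_1(b,q)-\lambda_1(b',q')|\le Ce^{-cn}+2C_1^{n+1}\delta .$$
Taking $n=\lfloor\log(1/\delta)/(2\log C_1)\rfloor$ proves the theorem. ∎
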